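\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem*{hyp}{Hypothesis (V)}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\GO}{\mathcal G}
\newcommand{\hh}{\widehat h}
\newcommand{\Ch}{\widehat C}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Algebraic relations between grand orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The grand orbit of $x$ under $f$ consists of all iterated preimages of
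the points $x,f(x),f(f(x)),\dots$. We prove that two monic nonlinear
complex polynomials with grand orbits sharing infinitely many points have a
common iterate, apart from monomial and Chebyshev exceptions. We also show
that a curve containing infinitely many points of a product of two polynomial
grand orbits is preperiodic, apart from such exceptions and one explicit
arithmetic configuration. Assuming Vojta's height inequality for curves, we
remove this configuration and extend the result to rational functions.
\end{abstract}

\maketitle

\section{Introduction}

A rational function $f$ of degree at least two partitions the Riemann sphere
into its \emph{grand orbits}
\[
\GO_f(x):=\{z: f^a(z)=f^b(x)\text{ for some }a,b\ge0\},
\]
where $f^a$ is the $a$-th iterate. Requiring $a=b$ gives the \emph{small
orbit} of $x$. If a forward orbit is the dynamical counterpart of a cyclic
group, then a grand orbit is the counterpart of its division group. Ghioca,
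Tucker and Zieve \cite{GTZ1,GTZ2} showed that forward orbits of two nonlinear
polynomials with no common iterate share only finitely many points. This
paper treats the same question for grand orbits.

\begin{thm}\label{monic}
Let $f,g\in\C[X]$ be monic of degrees $d,d'\ge2$, and let $x,y\in\C$. If
$\GO_f(x)\cap\GO_g(y)$ is infinite, then either $f$ and $g$ have a common
iterate, or one linear change of variable carries $(f,g)$ to
$(\alpha X^d,\beta X^{d'})$ or to $(\pm T_d,\pm T_{d'})$.
\end{thm}

Here $T_d(t+t^{-1})=t^d+t^{-d}$. The exceptions are needed: the grand orbits
of $1$ under $X^2$ and $X^6$ both contain all roots of unity of $2$-power
order.

We deduce Theorem~\ref{monic} from results on arbitrary curves. Call $f$
\emph{special} if it is a Latt\`es map or is conjugate to $X^{\pm d}$ or
$\pm T_d$. Call a curve $C\subset\PP\times\PP$ \emph{transversal} if it is
irreducible and neither coordinate is constant on it, and \emph{preperiodic}
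if it is preperiodic under $(f^m,g^n)$ for some $m,n\ge1$. A point is
\emph{wandering} if its forward orbit is infinite. For a polynomial $f$, we
say that $x$ \emph{escapes} at a place $v$ if $|f^n(x)|_v\to\infty$.

\begin{defi}
Let $f,g$ be nonlinear polynomials and $x,y\in\C$ wandering points. The pairs
$(f,x)$ and $(g,y)$ are \emph{separated} if, after a linear conjugation of
each, both are defined over a number field $K\subset\C$, neither point escapes
at a finite place of $K$, and there is no infinite place of $K$ at which both
escape.
\end{defi}

The pairs are therefore not separated if both forward orbits are unbounded
in $\C$, or if both pairs are defined over $\Q$, or if one pair cannot be
defined over $\Qbar$, or if one point is preperiodic.

For separated pairs, and for rational functions, we need a weak form of
Vojta's height inequality for curves \cite{Voj}. For a number field $L$ put
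$\delta(L):=\log|\operatorname{disc}L|/[L:\Q]$.

\begin{hyp}
Let $\Gamma$ be a smooth projective curve of genus at least two over a number
field $K$, with an ample height $h$, and let $D\ge1$. There is a constant $c$
such that $h(P)\le c\,(1+\delta(K(P)))$ whenever $P\in\Gamma(\Qbar)$ and
$[K(P):K]\le D$.
\end{hyp}

A proof of Vojta's conjecture has been announced in \cite{OAI}. We have not
examined that work, and every statement below which depends on (V) says so.

\begin{thm}\label{curves}
Let $f,g\in\C(X)$ have degree at least two, and suppose they are not both
special. Let $C$ be a transversal curve containing infinitely many points of
$\GO_f(x)\times\GO_g(y)$. Assume that either
\begin{enumerate}
\item[(a)] $f,g$ are polynomials, $x,y\in\C$, and $(f,x)$, $(g,y)$ are not
separated; or
\item[(b)] Hypothesis {\rm(V)} holds.
\end{enumerate}
Then $C$ is preperiodic.
\end{thm}

\begin{cor}\label{diagonal}
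Let $f,g$ be as in Theorem~\ref{curves}, and suppose
$\GO_f(x)\cap\GO_g(y)$ is infinite. Assume {\rm(a)}, or {\rm(b)}, or
\begin{enumerate}
\item[(c)] $f,g$ are polynomials and the intersection meets infinitely many
small orbits of $f$.
\end{enumerate}
Then there are iterates $F=f^m$ and $G=g^n$, with $m,n\ge1$, such that
\begin{equation}\label{levinrel}
F\circ F=F\circ G\quad\text{and}\quad G\circ G=G\circ F.
\end{equation}
\end{cor}

This conclusion is best possible. If \eqref{levinrel} holds then $F$ and $G$
have the same small orbits, and a small orbit is infinite unless the grand
orbit containing it is finite. The pair $X^2+1$, $-X^2-1$ satisfies
\eqref{levinrel} and has no common iterate. If the forward orbits themselves
have infinite intersection, however, then \eqref{levinrel} forces $F=G$.
Indeed, some wandering $z$ then satisfies $F^i(z)=G^j(z)=G(F^{j-1}(z))$ for
infinitely many $(i,j)$. Applying $F$ gives $i=j$, so $F$ and $G$ agree at
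infinitely many points.

The theorem of \cite{GTZ2} was recently extended to forward orbits of rational
functions by Pakovich \cite{Pak2}. Those proofs rest on the theorems of Siegel
and Faltings, and use the fact that a forward orbit lies in one finitely
generated field. At the opposite extreme, points of small height are handled
by the dynamical Bogomolov theorem of Ghioca, Nguyen and Ye \cite{GNY}. A
grand orbit also contains points of unbounded degree whose heights are not
small, and neither method reaches these.

The closest earlier work is by Schmidt \cite{Sch}. He treats curves in
$\GO_f(x)^2$, for one polynomial and one point over a number field, provided
$x$ escapes at a finite place of good reduction prime to $\deg f$. For the
small orbit of $x$ he needs no such proviso. Following a suggestion of Ghioca,
he also states a conjecture on products of grand orbits of rational functions
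\cite[Conj.~1]{Sch}. Theorem~\ref{curves} addresses its two-variable case. We
follow Schmidt in working at a place of escape, using equipotential curves at
infinite places and roots of unity at finite places.

Our method for polynomials is to find many Galois conjugate points of $C$ with
the same image under $(f^m,g^n)$. This forces the maps
$C\to(f^m,g^n)(C)$ to have unbounded degree, and their ramification points
then supply points of small height on $C$. For rational functions, (V) shows
that a Galois orbit fills a positive proportion of a fibre of an iterate. We
combine this with an unconditional rigidity theorem for measures of maximal
entropy which are not mutually singular (Theorem~\ref{rigid}).

Section~\ref{sec:bounded} deals with points of bounded degree.
Sections~\ref{sec:green} and \ref{sec:poly} treat polynomials over number
fields, and Sections~\ref{sec:measure} and \ref{sec:rational} treat rational
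functions. We pass to $\C$ in Section~\ref{sec:spec}, prove
Theorem~\ref{monic} and Corollary~\ref{diagonal} in Section~\ref{sec:main},
and close with the questions left open.

\begin{notation}
Throughout, $d=\deg f\ge2$ and $d'=\deg g\ge2$. We write $J_f$ for the Julia
set, $\mu_f$ for the measure of maximal entropy, and $\hh_f$ for the canonical
height. The smooth projective model of $C$ is $\Ch$, and $X,Y$ are the
coordinate functions on it. A primitive $M$-th root of unity is denoted
$\zeta_M$.
\end{notation}

\section{Points of small height or bounded degree}\label{sec:bounded}

We use the following result \cite[Thm.~1.1]{GNY}.

\begin{thm}[Ghioca--Nguyen--Ye]\label{gny}
Let $f,g\in\C(X)$ be not both special. A transversal curve $C$ is preperiodic
if it has infinitely many points with both coordinates preperiodic. If
$f,g,C$ are defined over $\Qbar$, it suffices that $C$ have distinct points
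$(z_n,w_n)$ with $\hh_f(z_n)+\hh_g(w_n)\to0$.
\end{thm}

Note that $C$ is preperiodic as soon as some $(f^i,g^j)(C)$ is. Also, if one
coordinate of a point on a preperiodic transversal curve is preperiodic, then
so is the other.

Let $x$ be wandering. If $f^a(z)=f^b(x)$, the \emph{level} of $z$ is
$\ell=b-a$. The points of a given level form one small orbit. If $\ell\ge0$,
the \emph{depth} of $z$ is the least $a$ with $f^a(z)=f^{a+\ell}(x)$.

In the rest of this section everything is defined over a number field $K$.
Then $\hh_f(z)=d^\ell\,\hh_f(x)$, and a point of depth $a$ has degree at most
$d^a$ over $K$.

We recall the local structure of a map $f$ of good reduction over a finite
extension $L$ of $\Q_p$. Some iterate $F$, whose exponent depends only on $L$,
sends every point of $\PP(L)$ into a residue class fixed by $F$. On such a
class $F$ is a power series with integral coefficients. Its action on the
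$L$-points of the class is either an isometry or a strict contraction. In the
second case there is a fixed point $\alpha$, and
\begin{equation}\label{local}
F(\alpha+\tau)=\alpha+c\tau^r+\cdots,\qquad c\ne0 .
\end{equation}
Near $\alpha$, the map $F$ is analytically conjugate over $L$ to
$\tau\mapsto c\tau^r$.

The next lemma is a form of the dynamical cancellation of \cite{BMS}.

\begin{lemma}\label{cancel}
If $x$ is wandering, then points of $\GO_f(x)$ with nonnegative level and
bounded degree have bounded depth.
\end{lemma}

\begin{proof}
At a place of good reduction, all these points lie in $\PP(L)$ for one local
field $L$. Let $z$ have level $\ell$, and put $x'=f^\ell(x)$. Then $F(z)$ and
$F(x')$ lie in the same fixed class. If $F$ is an isometry there, they are
equal. Otherwise, after boundedly many steps both orbits lie in the disc where
$F$ is conjugate to $c\tau^r$. Their coordinates there are nonzero, since $x$
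is wandering. The ratio of these coordinates is a root of unity in $L$ of
order dividing a power of $r$, so the orbits meet after boundedly many
further steps.
\end{proof}

\begin{prop}\label{bounded}
Let $f,g$ be not both special. A transversal curve $C$ with infinitely many
points of bounded degree in $\GO_f(x)\times\GO_g(y)$ is preperiodic.
\end{prop}

\begin{proof}
By Northcott's theorem $x,y$ are wandering and the levels of both coordinates
tend to infinity. By Lemma~\ref{cancel}, after replacing $C$ by an image we
may assume that it contains points $(f^i(x),g^j(y))$ with $i,j\to\infty$. The
rest is Pakovich's argument for the diagonal \cite{Pak2}.

Say $f$ is not special. By \cite[Thm.~3.4]{Pak1}, in the form
\cite[Cor.~1.1]{Pak2}, there is a constant $D_f$ with this property: if $U$ is
a nonconstant function on a curve, and the curves $f^m(X)=U$ are all
irreducible and of bounded genus, then $\deg U\le D_f$. For a transversal
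curve $\Gamma$, the number of components of $(f^m,\id)^{-1}(\Gamma)$ is
nondecreasing and bounded. Hence for large $m$ each component either has genus
at least two or has $\deg X\le D_f$.

Let $t$ be a periodic point of $f$. Given $n$, take $m$ to be a large multiple
of its period. Some component $C_n$ of $(f^m,g^n)^{-1}(C)$ has infinitely many
$K$-points. It is defined over $K$, and by Faltings' theorem $\deg X\le D_f$
on it. Choose $(t,s_n)\in C_n$. Then $s_n$ has degree at most $D_f$ over
$K(t)$, and $(t,g^n(s_n))\in C$. So some $u$ with $(t,u)\in C$ equals
$g^n(s_n)$ for infinitely many $n$. Since $\hh_g(s_n)=\hh_g(u)/d'^{\,n}$,
Northcott's theorem forces $\hh_g(u)=0$. As $t$ was arbitrary,
Theorem~\ref{gny} applies.
\end{proof}

Call a sequence $(z_n)$ in $\GO_f(x)$ \emph{low} if $\hh_f(z_n)\to0$, and
\emph{high} if $x$ is wandering and all levels are nonnegative. Every sequence
has a subsequence which is low, or which becomes high after applying a fixed
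iterate of $f$. A sequence of distinct smooth points $P_n=(z_n,w_n)$ of $C$ in
$\GO_f(x)\times\GO_g(y)$ is \emph{reduced} if its degrees tend to infinity and
each coordinate is low or high. By Proposition~\ref{bounded}, to prove
Theorem~\ref{curves} over $K$ we may assume that $C$ carries a reduced
sequence. Since $C$ is transversal, the degrees of both coordinates tend to
infinity, and the $z_n$ have bounded height if and only if the $w_n$ do.

Finally, we recall the equidistribution theorem \cite{Yuan}: for any embedding
$K\subset\C$, the Galois orbits over $K$ of a low sequence whose degrees tend
to infinity equidistribute to $\mu_f$.

\section{Equipotential curves}\label{sec:green}

In this section and the next, $f$ and $g$ are \emph{normalized} polynomials:
they are monic and their second coefficients vanish. Every nonlinear
polynomial is linearly conjugate to such a polynomial.

Let $\Phi_f=X+O(1/X)$ be the B\"ottcher series, so that
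$\Phi_f\circ f=(\Phi_f)^d$, and let $\Psi_f$ be its inverse. Both have
coefficients in the field of $f$, and both converge near $\infty$ over $\C$
and over $\C_p$ \cite[\S2.4]{FG}. If $\Psi_f$ is algebraic then $f$ is
special \cite{BB}. If $f$ is special then $\Psi_f=t+c/t$ with $c^d=c$.

Over $\C$, the Green function $G_f=\lim d^{-n}\log^+|f^n|$ is continuous and
satisfies $G_f\circ f=d\,G_f$. Where it is positive, it is harmonic and not
locally constant. For large $r_0$, the map $\Phi_f$ takes $\{G_f>r_0\}$
biholomorphically onto $\{\log|t|>r_0\}$, and $\log|\Phi_f|=G_f$.

\begin{lemma}\label{boundary}
Let $f$ be non-special. Let $W$ be a connected Riemann surface,
$\xi\colon W\to\C$ a nonconstant holomorphic function, and $h$ a harmonic
function on $W$. If $h=G_f\circ\xi>0$ on some nonempty open set, then
$h=G_f\circ\xi>0$ on all of $W$.
\end{lemma}

\begin{proof}
Equality holds on a component $\Omega$ of $\{G_f\circ\xi>0\}$. Since $h$
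vanishes on $\partial\Omega$, this is also a component of $\{h>0\}$. Suppose
$\Omega\ne W$. Then $\partial\Omega$ contains an arc, and hence a point where
$dh\ne0$. Take a local coordinate $s$ there with $\re s=h$. Thus $\xi$ is
holomorphic on a disc $B$ centred on the imaginary axis, and
$G_f(\xi(s))=\re s$ on the right half of $B$.

After an imaginary translation of $s$, we have
$\Phi_f(f^k(\xi(s)))=\exp(d^ks)$ on an open subset of $B$, for all large $k$.
So $f^k(\xi(s/d^k))$ continues $\Psi_f(\exp s)$ to the disc $d^kB$. Letting
$k\to\infty$ and using periodicity, we see that $\Psi_f$ extends
holomorphically to $\C^*$. The identity $\Psi_f(t^d)=f(\Psi_f(t))$ persists,
and gives $G_f(\Psi_f(t))=O(\log(1/|t|))$ as $t\to0$. Hence $\Psi_f$ is a
Laurent polynomial and $f$ is special, a contradiction.
\end{proof}

For $f=g$ and $r=r'$, the next result is due to Schmidt \cite[Thm.~3]{Sch}.

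\begin{prop}\label{reflect}
Let $f,g$ be non-special, let $C$ be transversal, and let $r,r'>0$. Put
$u=G_f(X)/r$ and $u'=G_g(Y)/r'$ on $\Ch$. If $P_0$ is a non-isolated point of
$\{u=u'=1\}$, then $u=u'$ near $P_0$.
\end{prop}

\begin{proof}
Both functions are harmonic near $P_0$, so both equal $1$ on an analytic arc
through $P_0$. The Schwarz reflection $\Lambda$ in this arc satisfies
$u\circ\Lambda=2-u$ and $u'\circ\Lambda=2-u'$. Let $\Omega$ and $\Omega'$ be
the components of $\{0<u<2\}$ and $\{0<u'<2\}$ containing $P_0$. We first
show that they coincide.

Let $U$ be the component of $\{\epsilon<u'<2-\epsilon\}$ containing $P_0$. For
large $k$, the map $\psi=\Phi_g\circ g^k\circ Y$ takes $U$ properly onto a
round annulus. If $\iota$ is the reflection in the core circle of this
annulus, then $\psi\circ\Lambda=\iota\circ\psi$ near $P_0$. Let $U^*$ be $U$
with the conjugate complex structure, and consider the analytic curve
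\[
\{(P,Q)\in U\times U^*:\psi(Q)=\iota(\psi(P))\}.
\]
Let $W$ be the normalization of its irreducible component containing the graph
of $\Lambda$, with projections $p,q$. Since $p$ is proper and nonconstant,
$p(W)=U$.

Consider the subset of $W$ where $u\circ p$ and $u\circ q$ are positive and
finite, and let $W'$ be its component containing the graph. On $W'$ we have
$u\circ p+u\circ q=2$. At a boundary point of $W'$, one summand would be $0$
and the other $2$. The latter is harmonic near that point, so it would give a
harmonic continuation of the former, contrary to Lemma~\ref{boundary}. Hence
$W'=W$ and $U\subset\Omega$. Letting $\epsilon\to0$ gives
$\Omega'\subset\Omega$, and by symmetry $\Omega=\Omega'$.

On $\partial\Omega$ both $u$ and $u'$ take values in $\{0,2\}$. Suppose that
$u=0$ and $u'=2$ at some boundary point. Near it, $\Omega$ is a union of
sectors bounded by analytic arcs of $\{u'=2\}$, and $u$ vanishes on these
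arcs. By reflection, $u$ continues harmonically from a sector across such an
arc, contrary to Lemma~\ref{boundary}. The opposite case is symmetric. So
$u=u'$ on $\partial\Omega$, and the maximum principle gives $u=u'$ on
$\Omega$.
\end{proof}

\begin{cor}\label{julia}
Let $f$ be non-special, $C$ transversal, and $r>0$. Put
$S=\{G_f(X)=r\}\subset\Ch$. Then $Y(S)$ does not contain $J_g$.
\end{cor}

\begin{proof}
Suppose it does. Take a disc meeting $J_g$ over which $Y$ is unramified. The
part of $J_g$ in this disc is covered by the closed sets $\sigma^{-1}(S)$,
where $\sigma$ runs over the finitely many sections of $Y$. So on a smaller
disc $U$ meeting $J_g$, one algebraic function $\xi=X\circ\sigma$ satisfies
$G_f\circ\xi=r$ on $U\cap J_g$.

Let $w_0\in U$ be a repelling fixed point of some $g^k$. Since $w_0$ is not
isolated in $J_g$, Proposition~\ref{reflect} applies to the pair $(f,f)$ and
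the curve traced by $(\xi(w),\xi(g^k(w)))$. It shows that $G_f\circ\xi$ is
invariant under $g^k$ near $w_0$. Iterating the contracting inverse branch
shows that $G_f\circ\xi$ is constant near $w_0$, which is false.
\end{proof}

\section{Polynomials over number fields}\label{sec:poly}

Now $f,g,x,y$ and the transversal curve $C$ are defined over a number field
$K$, and $f,g$ are not both special. We say that $C$ \emph{collapses} if the
maps $C\to(f^m,g^n)(C)$ have unbounded degree. For related results on the
degrees of iterated images of curves, see \cite{SY}.

\begin{prop}\label{collapse}
If $C$ collapses then it is preperiodic.
\end{prop}

\begin{proof}
Say $f$ is non-special. Put $C_m=(f^m,g^m)(C)$. The degree $N_m$ of
$\pi_m\colon\Ch\to\Ch_m$ tends to infinity. Let $\Sigma\subset\Ch$ be the set
of points at which some $\pi_m$ ramifies. If $P\in\Sigma$ is not a pole or a
ramification point of $X$ or $Y$, then $X(P)$ and $Y(P)$ are iterated
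preimages of critical points of $f$ and $g$. Only finitely many such
preimages have canonical height above a given positive bound. So
Theorem~\ref{gny} applies if $\Sigma$ is infinite.

Suppose $\Sigma$ is finite. For large $m$ the genus of $\Ch_m$ is constant and
at most one. It is not one: otherwise the maps $\Ch_m\to\Ch_{m'}$ would be
unramified of unbounded degree, while the poles of $X$ on $\Ch_m$ form a union
of their fibres. So the genus is zero.

If $\Ch_m\to\Ch_{m'}$ ramifies at $Q$, then $\pi_m^{-1}(Q)\subset\Sigma$. This
fibre contributes at least $N_m-|\Sigma|$ to the ramification of $\pi_m$,
whose total is $2N_m+O(1)$. So for a fixed large $m$ there are at most two
such points $Q$, as $m'$ varies. In a suitable coordinate $t$ on $\Ch_m$, the
maps $\Ch_m\to\Ch_{m'}$ are therefore quotients by rotation groups of
unbounded order. The function $G_f(X)$ on $\Ch_m$ is invariant under these
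groups, so it depends only on $|t|$. Thus $X$ has no pole in $\C^*$, and near
a pole $G_f(X)=a\log|t|+b$ with $a\ne0$. This contradicts
Lemma~\ref{boundary} with $W=\C^*$.
\end{proof}

\begin{lemma}\label{kummer}
Let $k$ be a finite extension of $\Q$ or $\Q_p$, and let $D\ge2$. There is a
constant $c>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $M$ divides a power of $D$, then $[k(\zeta_M):k]\ge cM$.
\item[(ii)] If the order $N$ of $s$ in $\overline k^*/k^*$ divides a power of
$D$, then $[k(s):k(s^{D^m})]\ge c\min(N,2^m)$ for all $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a prime $q\mid D$, let $k(\zeta_{2q})$ contain exactly $q^i$ roots of
unity of $q$-power order. Then $q^{j-i}$ divides $[k(\zeta_{q^j}):k]$ for
$j\ge i$. This gives (i).

For (ii), let $M$ be the number of roots of unity in $k(s)$ of order dividing
a power of $D$. Put $k'=k(\zeta_M)$ and $n=[k(s):k']$. The norm of $s$ to $k'$
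is $s^n$ times an $N$-th root of unity in $k(s)$, so $s^n\in k'$. The
conjugates of $s^n$ over $k$ differ from it by $N$-th roots of unity in $k'$,
so $s^{nM}\in k$. Hence $[k(s):k]\ge cnM\ge cN$. On the other hand,
$[k(s^{D^m}):k]\le N/\gcd(N,D^m)$, and $\gcd(N,D^m)\ge\min(N,2^m)$.
\end{proof}

Suppose $x$ escapes at a finite place $v$ and $(z_n)$ is high. After applying
a fixed iterate of $f$, all $z_n$ lie in a neighbourhood of $\infty$ on which
$\Phi_f$ and $\Psi_f$ are inverse to each other. If $z_n$ has level $\ell_n$,
then
\begin{equation}\label{roots}
\Phi_f(z_n)=\omega_n\Phi_f(f^{\ell_n}(x)),\qquad
K_v(f^m(z_n))=K_v(\omega_n^{d^m})\quad(m\ge0),
\end{equation}
where $\omega_n$ is a root of unity of order dividing a power of $d$. A bound
on this order bounds the depth of $z_n$. So the order tends to infinity if the
degree of $z_n$ over $K$ does.

\begin{prop}\label{common}
Let $f,g$ be non-special, and suppose $C$ carries a reduced sequence with both
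coordinates high. If $x$ and $y$ escape at the same place $v$, then $C$ is
preperiodic.
\end{prop}

\begin{proof}
We show that $C$ collapses. First let $v$ be finite. After replacing $C$ by an
image, \eqref{roots} applies to both coordinates. So
$K_v(P_n)=K_v(\zeta_{M_n})$, where $M_n\to\infty$ is the least common multiple
of the two orders. Fix $m$. For large $n$ some prime $q$ has $q^m\mid M_n$,
and then $(f^m,g^m)(P_n)$ is defined over $K_v(\zeta_{M_n/q^m})$. By
Lemma~\ref{kummer}(i), at least $c2^m$ conjugates of $P_n$ have the same image
as $P_n$. Thus $C\to(f^m,g^m)(C)$ has degree at least $c2^m$.

Now let $v$ be given by an embedding $K\subset\C$. All conjugates of $P_n$
over $K$ satisfy $G_f(X)=r_n$ and $G_g(Y)=r_n'$, where $r_n,r_n'>0$ are
determined by the levels. Passing to a subsequence, either both are constant
or both tend to infinity. We claim that there is a $\lambda>0$ such that, for
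suitable $n$, the function $G_g(Y)-\lambda G_f(X)$ is constant near
arbitrarily many conjugates of $P_n$.

In the constant case the conjugates lie in a fixed compact real analytic set.
This set has finitely many isolated points, and Proposition~\ref{reflect}
applies at the others.

In the other case, unboundedly many conjugates approach one common pole of $X$
and $Y$. In a local coordinate $\tau$ there,
\[
G_f(X)=-a\log|\tau|,\qquad G_g(Y)=-b\log|\tau|+\re\eta(\tau),
\]
with $\eta$ holomorphic. These conjugates lie on one small circle
$|\tau|=\rho_n$ and give the same value to $\re\eta$. If $\eta-\eta(0)$ had a
zero of finite order $j$, then $\re\eta$ would take each value at most $2j$
times on a small circle. So $\eta$ is constant, and the claim holds with
$\lambda=b/a$.

For fixed $n$ and large $m$, the map $(f^m,g^m)$ sends all these conjugates to
one $K$-point, which lies in the domain of $(\Phi_f,\Phi_g)$. It sends the
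germ of $C$ at each of them onto the smooth germ through that point on which
\[
d'^{\,-m}\log\Phi_g(Y)-\lambda d^{-m}\log\Phi_f(X)
\]
is constant. So the conjugates lie in a single fibre of the map of smooth
models, and $C$ collapses.
\end{proof}

Call $(z_n)$ \emph{branched} if for every $N$ there is an $m$ such that
$[K(z_n):K(f^m(z_n))]\ge N$ for all large $n$. This property is unaffected by
a finite extension of $K$. Its use below is modelled on Boxall's argument for
torsion points \cite{Box}.

\begin{lemma}\label{branched}
A sequence in $\GO_f(x)$ whose degrees tend to infinity is branched if $f$ is
special. The same holds if the sequence is high and $x$ escapes at a finite
place.
\end{lemma}

\begin{proof}
If $f$ is special, write $x=\Psi_f(s)$ and $z_n=\Psi_f(s_n)$, and enlarge $K$
to contain $s$. Then $s_n^{d^a}\in K$ for some $a$, and
$[K(s_n):K(z_n)]\le2$. So Lemma~\ref{kummer}(ii) applies. In the second case,
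apply that lemma to $\omega_n$ over $K_v$ and use \eqref{roots}. The relative
degree over $K$ is at least the relative degree over $K_v$.
\end{proof}

\begin{prop}\label{transfer}
If $g$ is non-special and $C$ carries a reduced sequence with $(z_n)$
branched, then $C$ is preperiodic.
\end{prop}

\begin{proof}
Given $N$, take $m$ as in the definition. For large $n$ choose conjugates
$P_n^1=P_n,P_n^2,\dots,P_n^N$ whose first coordinates are distinct and have
the same image under $f^m$. The subset of $C^N$ defined by
$f^m(X_1)=\dots=f^m(X_N)$ is finite over each factor. So infinitely many of
our tuples lie on one irreducible curve $T$ in this subset. On $T$ the
functions $X_i$ are distinct and have equal degrees. Hence the projections
$T\to C$ have equal degrees, and so do the functions $Y_i$.

Let $D_i$ be the transversal curve parametrized by $(Y_1,Y_i)$. It contains
infinitely many points $(w_n,w_n^i)$, with $w_n^i$ conjugate to $w_n$. If
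$(w_n)$ is low, then $D_i$ is preperiodic for the pair $(g,g)$ by
Theorem~\ref{gny}. If $(w_n)$ is high, then $\hh_g(y)>0$, so $y$ escapes at
some place, and Proposition~\ref{common} gives the same conclusion. Comparing
degrees shows that the two exponents are equal. So $(g^k,g^k)(D_i)$ is
periodic under $(g,g)$ for all large $k$.

By \cite[Thm.~6.24]{MS}, a transversal curve periodic under $(g,g)$ is the
graph, over one of the two axes, of a polynomial commuting with an iterate of
$g$. Since $\deg Y_i=\deg Y_1$, this polynomial is linear. Thus
$g^k(Y_i)=\sigma_i(g^k(Y_1))$, where $\sigma_i$ lies in the group $S$ of
linear polynomials commuting with an iterate of $g$. The elements of $S$ are
rotations commuting with $\Phi_g\ne X$, so $S$ is finite. At least $N/|S|$ of
the $\sigma_i$ coincide, so $C\to(f^m,g^k)(C)$ has degree at least $N/|S|$.
Hence $C$ collapses.
\end{proof}

\begin{thm}\label{polynf}
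Suppose $Z=C\cap(\GO_f(x)\times\GO_g(y))$ is infinite and $C$ is not
preperiodic. Then $f$ and $g$ are both non-special, the pairs $(f,x)$ and
$(g,y)$ are separated, and the levels of both coordinates are bounded below
on $Z$.
\end{thm}

\begin{proof}
From any sequence of distinct points of $Z$ we obtain a reduced sequence on an
image of $C$. By Lemma~\ref{branched} and Proposition~\ref{transfer}, neither
polynomial is special. By Theorem~\ref{gny} some coordinate is high, say
$(z_n)$. By Lemma~\ref{branched} and Proposition~\ref{transfer} again, $x$
escapes at no finite place. So it escapes for some embedding $K\subset\C$.

Suppose $(w_n)$ is low. Then the $z_n$ have bounded height, so we may assume
their level is constant. All conjugates of all $P_n$ then lie in one compact
set $S=\{G_f(X)=r\}$ with $r>0$. Equidistribution gives $J_g\subset Y(S)$,
contrary to Corollary~\ref{julia}.

So both coordinates are high. As the initial sequence was arbitrary, the
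levels are bounded below. By symmetry $y$ escapes at no finite place, and by
Proposition~\ref{common} the pairs are separated.
\end{proof}

\section{Measures of maximal entropy}\label{sec:measure}

In this section $f,g\in\C(X)$ and $\mu=\mu_f$. Discs and norms of derivatives
are spherical, and $\|\cdot\|_V$ is the total variation of a measure on $V$.
We use the following standard facts \cite{Lyu,PU}. The measure $\mu$ has
support $J_f$ and satisfies $f^*\mu=d\cdot\mu$. Its local potentials are
H\"older continuous, so $\mu(B(z,\rho))=O(\rho^\gamma)$ for some $\gamma>0$.
It is ergodic, and $\log\|Df\|$ is integrable with positive integral. For
almost every backward orbit $(z_{-n})$ in the natural extension, the
corresponding branches of $f^{-n}$ are univalent on a fixed disc about $z_0$,
and the diameters of their images tend to zero.

We also use the following case of \cite[Thm.~1]{Lev}.

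\begin{thm}[Levin]\label{levin}
Let $f$ be non-special and let $V$ be a disc centred on $J_f$. Let
$\mathcal H$ be a normal family of holomorphic maps $h\colon V\to\PP$ with
$h^*\mu=\mu$, having no constant limit. Then $\mathcal H$ is finite.
\end{thm}

\begin{cor}\label{genus}
If $f$ is non-special, then only finitely many irreducible curves of genus at
most one are components of some curve $f^k(X)=f^k(Y)$.
\end{cor}

\begin{proof}
Fix five disjoint discs centred on $J_f$, each of measure less than $1/2$. On
such a component, $X^*\mu=Y^*\mu$. If $\deg X=n$, then $X$ has total
ramification at most $2n$, hence at most $2n/5$ over one of the discs, say
$V$. The components of $X^{-1}(V)$ of degree greater than one therefore have
total degree at most $4n/5$. So the curve contains the graph of some
$h\colon V\to\PP$ with $h^*\mu=\mu$.

Each such $h$ omits a set of measure at least $1/2$. This set contains three
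points whose mutual distances are bounded below, so the maps $h$ form a normal
family. There is no constant limit, because along a sequence with a constant
limit, continuity of the potentials gives $h^*\mu\to0$. Now apply
Theorem~\ref{levin}.
\end{proof}

\begin{thm}\label{rigid}
Let $f,g$ be not both special and let $C$ be transversal. If $X^*\mu_f$ and
$Y^*\mu_g$ are not mutually singular on $\Ch$, then $C$ is preperiodic.
\end{thm}

The proof uses the rescaling method of \cite{LP,DFG,JX}. In those papers the
measures are assumed to be equal, or absolutely continuous, on an open set.
Lemma~\ref{gap} below lets us weaken this hypothesis. A similar gap phenomenon
for self-similar sets appears in \cite{EKM}.

Call a radius $\rho$ \emph{$L$-good} at $z$ if some $f^n$ maps $B(z,\rho)$
injectively into a hemisphere, with $\rho\|Df^n(z)\|\ge1/L$. By Koebe's
theorems, $f^n$ then multiplies distances in $B(z,\rho/2)$ by a factor
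comparable to $1/\rho$, and $f^n(B(z,\rho/4))$ contains a disc of definite
radius about $f^n(z)$. The constants depend only on $L$.

\begin{lemma}\label{good}
\begin{enumerate}
\item[(i)] There is an $L$ such that, for $\mu$-almost every $z$, the set of
$t>0$ for which $e^{-t}$ is $L$-good at $z$ has lower density greater than
$1/2$.
\item[(ii)] For every disc $V$ meeting $J_f$ there are $L$ and $c>0$ such that
every small $\rho$ is $L$-good on a subset of $V$ of measure at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widehat\mu$ be the measure on the natural extension. Choose a set $A$ of
backward orbits with $z_0\in V$ and $\widehat\mu(A)>0$, a small $\rho_0>0$,
and an integer $N$, with the following property. For every orbit in $A$ and
every $n\ge N$, the branch of $f^{-n}$ maps $B(z_0,\rho_0)$ univalently into a
hemisphere, and $\log\|Df^n(z_{-n})\|\ge1$. After shrinking $A$, we may assume
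that all return times to $A$ are at least $N$.

Put $\varphi=\log\|Df^n(z_0)\|$, where $n$ is the first return time. Then
$\varphi\ge1$, and $\varphi$ is integrable on $A$. Let $S_j$ be its Birkhoff
sums under the return map. By Koebe's theorem there is a constant $\kappa$
such that $e^{-t}$ is $e^{\kappa+\lambda}$-good at $z_0$ whenever
$0\le t-\kappa-S_j\le\lambda$ for some $j\ge1$.

The suspension flow over $A$ with roof $\varphi$ is ergodic for the product of
$\widehat\mu$ and Lebesgue measure. The set $H_\lambda$ of points at height
greater than $\lambda$ has measure
$\int_A(\varphi-\lambda)^+\,d\widehat\mu$, which tends to zero as
$\lambda\to\infty$. The ergodic theorem now gives (i) for orbits starting in
$A$. Almost every other orbit enters $A$, which only shifts the $S_j$ by a
constant. This proves (i).

For (ii), choose $\lambda$ so that $H_\lambda$ has measure at most
$\widehat\mu(A)/2$, and put $L=e^{\kappa+\lambda+1}$. For large $t$, let
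$A_t\subset A$ be the set on which $e^{-t}$ is not $L$-good. On $A_t$, no
$S_j$ lies in $[t-\kappa-\lambda-1,\,t-\kappa]$. So the flow for time
$t-\kappa-1$ carries $A_t\times[0,1)$ into $H_\lambda$. Hence
$\widehat\mu(A_t)\le\widehat\mu(A)/2$.
\end{proof}

\begin{lemma}\label{gap}
Let $f$ be non-special and let $V$ be a small disc centred on $J_f$. Let
$h_i\colon V\to\PP$ be univalent maps converging uniformly to the identity,
with $\|h_i^*\mu-\mu\|_V\to0$. Then $h_i=\id$ for all large $i$.
\end{lemma}

\begin{proof}
Suppose not; we may assume that no $h_i$ is the identity. Choose a coordinate
in which $V=\{|z|<4\}$, and put $V'=\{|z|<1/2\}$. Let $\Delta_i(z)$ be the
distance from $z$ to $h_i(z)$, which we call the displacement. Choose positive
$\theta_i\to0$ with $\|h_i^*\mu-\mu\|_V\le\theta_i^2$. By the Besicovitch
covering theorem, all $z\in V'$ outside a set of measure $O(\theta_i)$ satisfy
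\begin{equation}\label{maximal}
\|h_i^*\mu-\mu\|_{B(z,\rho)}\le\theta_i\,\mu(B(z,\rho))
\quad\text{whenever }B(z,\rho)\subset V.
\end{equation}

We will rescale twice, in the following way. Suppose that $z_i\in V'\cap J_f$
satisfies \eqref{maximal}, that $\rho_i\to0$ is $L$-good at $z_i$ by means of
$f^{n_i}$, and that $\Delta_i\le\rho_i/4$ on $B(z_i,\rho_i)$. Along a
subsequence, the maps
$\widetilde h_i=f^{n_i}\circ h_i\circ f^{-n_i}$ are univalent on a disc
$\widetilde V$ centred on $J_f$, whose radius depends only on $L$. Since
$f^*\mu=d\cdot\mu$, they satisfy
$\|\widetilde h_i^*\mu-\mu\|_{\widetilde V}\le\theta_i$. Their displacement at
$f^{n_i}(z)$ is comparable to $\Delta_i(z)/\rho_i$.

The first rescaling makes the displacement nearly constant. Put
$\phi_i(z)=h_i(z)-z$ and $\epsilon_i=\max_{|z|\le1}|\phi_i|$. For large $i$ we
have $|\phi_i|\le1$ on $V$. By Jensen's formula, $\phi_i$ has
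$O(\log(1/\epsilon_i))$ zeros $\alpha$ with $|\alpha|\le2$. By the
Borel--Carath\'eodory inequality,
\[
\frac{\phi_i'(z)}{\phi_i(z)}=\sum_\alpha\frac1{z-\alpha}
+O(\log(1/\epsilon_i))\qquad(|z|\le1).
\]
The points within distance $\epsilon_i^{1/8}$ of these zeros have measure
tending to zero. By Lemma~\ref{good}(i), so do the points with no $L$-good
radius in $[\epsilon_i^{1/2},\epsilon_i^{1/4}]$. Choose
$z_i\in V'\cap J_f$ outside both sets and satisfying \eqref{maximal}, and let
$\rho_i$ be such a radius. On $B(z_i,\rho_i)$ the function $|\phi_i|$ is
$o(\rho_i)$, and it varies by a factor $1+o(1)$. So after rescaling we may
assume that $\Delta_i$ is comparable, uniformly on $V$, to a positive number
$\eta_i\to0$.

For the second rescaling, take $L$ and $c$ from Lemma~\ref{good}(ii) for the
new disc $V'$. Fix a large $M$, and put $\rho_i=M\eta_i$. For large $i$ there
is a point $z_i\in V'\cap J_f$ satisfying \eqref{maximal} at which $\rho_i$ is
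$L$-good. A subsequence of the rescaled maps converges to a univalent map
$\sigma_M$ with $\sigma_M^*\mu=\mu$, whose displacement is comparable to
$1/M$. The constants and the radius of the domain do not depend on $M$. Letting
$M\to\infty$, we get infinitely many distinct maps preserving $\mu$ on one
disc centred on $J_f$, and converging to the identity. This contradicts
Theorem~\ref{levin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Say $f$ is non-special. The measures have no atoms, so some univalent local
branch $h$ of $Y\circ X^{-1}$ has $h^*\mu_g$ not singular to $\mu_f$. By the
Lebesgue--Besicovitch theorem, there is a set of positive $\mu_f$-measure on
which
\[
\|h^*\mu_g-c(z)\mu_f\|_{B(z,\rho)}=o\bigl(\mu_f(B(z,\rho))\bigr)
\quad(\rho\to0),\qquad c(z)>0 .
\]
On this set $\mu_f\ll h^*\mu_g$. So we can choose $z\in J_f$ in it, with
$h(z)\in J_g$, such that Lemma~\ref{good}(i) holds for $f$ at $z$ and for $g$
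at $h(z)$. Both densities exceed $1/2$. Hence there are $\rho_i\to0$ such that
$\rho_i$ is $L$-good for $f$ at $z$ and $4\|Dh(z)\|\rho_i$ is $L$-good for $g$
at $h(z)$. The corresponding exponents $n_i,m_i$ tend to infinity.

Along a subsequence, the maps $h_i=g^{m_i}\circ h\circ f^{-n_i}$ converge on a
disc $V$ centred on $J_f$ to a univalent map $h_\infty$, which takes the
centre into $J_g$. There are $c_i>0$ with
$\|c_i^{-1}h_i^*\mu_g-\mu_f\|_V\to0$. Since $h_i^*\mu_g$ converges weakly to
the nonzero measure $h_\infty^*\mu_g$, the $c_i$ converge to some $c>0$, and
$h_\infty^*\mu_g=c\mu_f$.

Lemma~\ref{gap} applies to $h_\infty^{-1}\circ h_i$ on a smaller disc, and
gives $h_i=h_\infty$ for large $i$. The graph of $h_i$ lies in
$(f^{n_i},g^{m_i})(C)$, so these curves coincide for large $i$. Such a curve is
therefore invariant under $(f^{n_j-n_i},g^{m_j-m_i})$ for large $j$, and $C$
is preperiodic.
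\end{proof}

\section{Rational functions over number fields}\label{sec:rational}

In this section we assume (V), and everything is defined over a number field
$K$. Inequalities of this kind have been used before to force ramification in
fields of iterated preimages, for instance in \cite{GNT}.

\begin{prop}\label{large}
Let $f$ be non-special, and let $(z_n)$ be a high sequence with depths
$a_n\to\infty$. There is a $c>0$ such that $[K(z_n):K]\ge c\,d^{a_n}$. In
particular, $(z_n)$ is branched.
\end{prop}

\begin{proof}
By Corollary~\ref{genus}, there is a $k$ such that every component of
$f^k(X)=f^k(Y)$ not contained in $f^{k-1}(X)=f^{k-1}(Y)$ has genus at least
two. Enlarge $K$ so that these components are defined over it.

Let $z=z_n$ have level $\ell$, depth $a\ge k$, and degree $D$ over $\Q$. The
point $(f^{a-k}(z),f^{a-k+\ell}(x))$ lies on one of these components, and is
smooth on it for large $n$. It generates a subfield of $K(z)$ of degree at
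most $d^k$ over $K$. Since $\delta$ does not decrease in extensions, (V) gives
\[
d^{a-k}\,\hh_f(z)\ll1+\delta(K(z))\le1+\delta(K)+\delta(\Q(z)).
\]
Mahler's bound for the discriminant of a polynomial gives
$\delta(\Q(z))\le\log D+2Dh(z)$. As $\hh_f(z)\ge\hh_f(x)>0$, the right side
above is $O(D\,\hh_f(z))$. Hence $d^a=O(D)$. Finally, $f^m(z)$ has degree at
most $d^{a-m}$ over $K$ when $a\ge m$, which gives the last assertion.
\end{proof}

\begin{thm}\label{ratnf}
Theorem~\ref{curves}{\rm(b)} holds when $f,g,x,y,C$ are defined over $K$.
\end{thm}

\begin{proof}
A grand orbit of $f$ is a union of at most two grand orbits of $f^2$. So after
iterating and conjugating, we may assume that each of $f,g$ either is a
normalized polynomial or has no finite grand orbit. Take a reduced sequence
$(P_n)$ on $C$.

Suppose both maps are polynomials. By Theorem~\ref{polynf}, we need only treat
non-special $f,g$ and high coordinates. Propositions~\ref{large} and
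\ref{transfer} then finish the proof.

So assume $g$ has no finite grand orbit. Enlarge $K$ as needed below, embed it
in $\C$, and let $\nu$ be a weak limit on $\Ch$ of the uniform probability
measures on the Galois orbits of the $P_n$. Passing to subsequences, we
determine $X_*\nu$ in each case.
\begin{enumerate}
\item If $(z_n)$ is low, then $X_*\nu=\mu_f$.
\item Let $(z_n)$ be high and $f$ non-special. If $f$ is a polynomial, suppose
also that $x$ does not escape in $\C$. The uniform measures on the fibres
$f^{-a}(b)$ converge to $\mu_f$, uniformly for $b$ in a compact set meeting no
finite grand orbit \cite{Lyu}. So Proposition~\ref{large} gives
$X_*\nu\le c^{-1}\mu_f$.
\item Let $(z_n)$ be high and $f$ a Latt\`es map. On the covering elliptic
curve, $z_n$ lifts to the sum of a $K$-point and a torsion point whose order
tends to infinity. Galois orbits of torsion points equidistribute to Haar
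measure \cite{Yuan}, so $X_*\nu=\mu_f$.
\item Otherwise $(z_n)$ is high, $f$ is a polynomial, and either $f$ is
special or $x$ escapes in $\C$. After applying a fixed iterate of $f$, the
conjugates of $z_n$ are points $\Psi_f(\omega s_n)$, with $s_n$ fixed and
$\omega$ running through a set of roots of unity. If $f$ is special, this set
is a Galois orbit. If not, it is a positive proportion of the $d^{a_n}$-th
roots of unity, by Proposition~\ref{large}. So $X_*\nu$ is either a point mass
or absolutely continuous with respect to length on finitely many analytic
arcs.
\end{enumerate}
For $g$ only the first three cases occur, so $Y_*\nu$ is absolutely continuous
with respect to $\mu_g$.

This rules out case (4) for $f$, because $\mu_g$ has no atoms and is singular
to length on analytic arcs. Singularity is clear for Latt\`es maps. For
non-special $g$ it follows from Zdunik's theorem \cite{Zd}, which says that
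$\mu_g$ is singular to the Hausdorff measure of dimension $\dim\mu_g$.

So $\nu$ is absolutely continuous with respect to both $X^*\mu_f$ and
$Y^*\mu_g$, and Theorem~\ref{rigid} applies.
\end{proof}

\section{Proof of Theorem~\ref{curves}}\label{sec:spec}

It remains to reduce to number fields. Let $R\subset\C$ be a finitely
generated ring. A \emph{pair over $R$} is a rational function $f$ with
coefficients in $R$ and resultant in $R^*$, together with a point $x\in R$. We
write $(f_s,x_s)$ for its image under a homomorphism $s$.

\begin{lemma}\label{escape}
Let $(f,x)$ be a pair over $R$, with $f$ a normalized polynomial and $x$
wandering. Suppose $x$ and the coefficients of $f$ are not all algebraic. Then
there are an embedding $s_0\colon R\to\C_p$ and a neighbourhood of $s_0$ in
$\operatorname{Hom}(R,\C_p)$ throughout which $x_s$ escapes.
\end{lemma}

\begin{proof}
View the fraction field $K$ of $R$ as a function field in one variable over a
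subfield $E$, chosen so that one of these numbers is nonconstant. If $f$ has a
nonconstant coefficient, then it is not isotrivial, because normalized forms
are unique up to roots of unity. By \cite[Thm.~B]{Ben}, the wandering point
$x$ then has positive canonical height over $E$, and so escapes at some place
of $K/E$. If $f$ is constant, then $x$ escapes at each of its poles.

In either case there is a place at which some $f^n(x)$ has a pole of higher
order than any coefficient $a_i$ of $f$. Expand the elements of $K$ as Laurent
series in a uniformizer $\tau$, with coefficients in a finite extension $E'$
of $E$, and embed $E'$ in $\C_p$. The series are algebraic, so they converge
for small $\tau\ne0$. Substituting a small element transcendental over $E'$
gives an embedding with $|f^n(x)|_p>\max(1,|a_i|_p)$. This is an open
condition, and it implies escape.
\end{proof}

\begin{lemma}\label{wander}
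Suppose we are given finitely many pairs over $R$ with wandering points, and a
neighbourhood $U$ of an embedding in $\operatorname{Hom}(R,\C_p)$. Then some
$s\in U$ with algebraic values keeps all these points wandering.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the ring of integers of a finite extension of some $\Q_q$.
We first show that if $s_1\colon R\to\mathcal O$ is injective and $x$ is
wandering, then $x_s$ is wandering for all $s\colon R\to\mathcal O$ near
$s_1$. As in Section~\ref{sec:bounded}, we may assume that $x_s$ lies in a
residue class fixed by an iterate $F_s$.

If $F_s$ is an isometry there, then a preperiodic $x_s$ is periodic, and its
period is bounded in terms of $\mathcal O$ \cite{MoS}. This gives finitely
many closed conditions on $s$, all of which fail at $s_1$.

Otherwise, the fixed point $\alpha_s$ in \eqref{local} is a simple root of
$F_s(X)=X$. So it and the coefficients in \eqref{local} are analytic functions
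of $s$, algebraic over $R$. Since $s_1$ is a generic point, those which vanish
at $s_1$ vanish nearby. Hence $r$ and $|c|$ are constant near $s_1$. For some
$n$ we have $0<|F_s^n(x_s)-\alpha_s|<|c|$ at $s_1$, and therefore near $s_1$.
From then on the distance to $\alpha_s$ is positive and strictly decreasing,
so $x_s$ is wandering.

After inverting an integer $N$, the ring $R$ is finite over a polynomial ring
$\Z[1/N][t_1,\dots,t_j]$. This extension is generically \'etale, so the image
of $U$ in $\C_p^j$ contains a ball. Choose a number field $k\subset\C_p$ such
that $k^j$ meets this ball. Choose a finite place $\lambda\nmid Np$ of $k$,
and an integral point $t^0\in k_\lambda^j$ with algebraically independent
coordinates. The homomorphisms of $R$ lying over integral points of
$k_\lambda^j$ all take values in one ring $\mathcal O$. Those over $t^0$ are
injective, and those over nearby points are close to them. By weak
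approximation, choose $t\in k^j$ in the ball and $\lambda$-adically near
$t^0$. Any $s\in U$ over $t$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
Suppose $C$ is not preperiodic. By Theorem~\ref{gny}, the points $x,y$ are not
both preperiodic, and there is a point $(t,u)\in C$ with $t\ne\infty$
preperiodic for $f$ and $u$ wandering for $g$. In case (a), normalize $f$ and
$g$. In case (b), conjugate them so that $x,y,t,u$ are finite.

If $f,g,x,y$ are algebraic, then so is $C$, since it has infinitely many
algebraic points. This contradicts Theorem~\ref{polynf} or
Theorem~\ref{ratnf}.

Otherwise, choose a ring $R$ over which all the data are defined. Absolute
irreducibility of a curve and specialness of a map are constructible
conditions. So after inverting an element of $R$, every $s\colon R\to\Qbar$
preserves the degrees, keeps $C$ transversal, and keeps a non-special map
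non-special. By Lemma~\ref{wander}, we can choose $s$ so that the wandering
points among $x,y,u$ remain wandering. In case (a), if $x$ and $y$ are both
wandering, Lemma~\ref{escape} lets us also require that $x_s$ or $y_s$ escape
at a finite place. So in case (a) the specialized pairs are not separated.

Extend $s$ to a $\Qbar$-valued place of the algebraic closure of the fraction
field of $R$. Say $x$ is wandering. We claim that specialization is
finite-to-one on $\GO_f(x)$. It preserves levels. If the claim failed, then
after applying an iterate of $f$ we would have points $z$ of one level
$\ell\ge0$, with unbounded depths $a$ and the same specialization. For large
$a$, the points $f^{a-1}(z)$ and $f^{a-1+\ell}(x)$ are distinct, but have the
same image under $f$ and the same specialization. So $f_s^{a-1+\ell}(x_s)$ is
a critical point of $f_s$ for infinitely many $a$. This is impossible, as
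$x_s$ is wandering.

Thus $C_s$ contains infinitely many points of
$\GO_{f_s}(x_s)\times\GO_{g_s}(y_s)$, and it is preperiodic by
Theorem~\ref{polynf} or Theorem~\ref{ratnf}. But it contains $(t_s,u_s)$, with
$t_s$ preperiodic and $u_s$ wandering. This is a contradiction.
\end{proof}

\section{Proofs of Corollary~\ref{diagonal} and Theorem~\ref{monic}}
\label{sec:main}

\begin{proof}[Proof of Corollary~\ref{diagonal}]
We first show that the diagonal is preperiodic. In cases (a) and (b) this is
Theorem~\ref{curves}. Let $f,g$ be polynomials, and suppose the diagonal is
not preperiodic. Then the pairs are separated. In normalizing coordinates the
diagonal becomes a line with infinitely many algebraic points, so it is
defined over $\Qbar$. By Theorem~\ref{polynf}, $f$ and $g$ are non-special and
the levels of the common points are bounded below. They are also bounded
above: otherwise the common points would be arbitrarily large at a place where
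$x$ escapes, and $y$ would escape there too. So the intersection meets only
finitely many small orbits of $f$, and (c) fails.

Some image of the diagonal is therefore invariant under a map $(f^m,g^n)$. On
its smooth model, the normalized pullbacks of $\mu_f$ and $\mu_g$ both equal
the measure of maximal entropy of the induced endomorphism. Pulling back to
the diagonal gives $\mu_f=\mu_g$. By \cite{Zd}, both maps are then
non-special. For non-special maps, the equality $\mu_f=\mu_g$ implies
\eqref{levinrel} by the theorem of Levin and Przytycki \cite{Lev,LP}; see also
\cite{Ye}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{monic}]
Suppose first that both polynomials are special. Their grand orbits lie in
$A(\Gamma)$ and $B(\Gamma)$, where $\Gamma\subset\C^*$ is a group of finite
rank, and each of $A,B$ is the relevant conjugating linear polynomial
evaluated at $t$ or at $t+t^{-1}$. By the Mordell--Lang theorem for tori
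\cite{Lau}, the curve $A(s)=B(t)$ contains a translate of a one-dimensional
subtorus. So $A(c_1\tau^a)=B(c_2\tau^b)$ identically, with $ab\ne0$. Comparing
coefficients shows that $A$ and $B$ are of the same type and have the same
constant term. In the Chebyshev case, their leading coefficients also agree up
to sign. This is the second alternative of the theorem.

Now suppose that $f,g$ are not both special. If the diagonal is preperiodic,
then \eqref{levinrel} holds, as above. So $\Phi_f\circ F$ and $\Phi_f\circ G$
differ by a root of unity. Since $F$ and $G$ are monic, $F=G$.

Suppose the diagonal is not preperiodic. Monic polynomials are normalized by
translations, so by the preceding proof we may assume the following. The
polynomials $f,g$ are monic and non-special over a number field $K$; the pairs
are separated; and there are infinitely many common points $z_n$ of one level.
The degrees of the $z_n$ tend to infinity, by Northcott's theorem.

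At each place $v$, at least one of $x,y$ does not escape. So all conjugates of
the $z_n$ lie in the $v$-adic filled Julia set $E_v$ of $f$ or of $g$. As the
polynomials are monic, $E_v$ has transfinite diameter $1$ \cite{BH}. It is the
unit disc for almost all $v$.

Now take an embedding $K\subset\C$ at which $x$ escapes. At this place we may
replace the filled Julia set of $g$ by its intersection with a curve
$\{G_f=r\}$, where $r>0$. By Corollary~\ref{julia}, the intersection does not
contain $J_g$, which is the support of the equilibrium measure. By uniqueness
of that measure, the intersection has transfinite diameter less than $1$. For
large $n$ this contradicts the product formula for the discriminant of $z_n$
over $K$.
\end{proof}

\section{Remaining questions}

Without (V), Theorem~\ref{curves} is not proved here for general rational
functions, or for separated pairs of polynomials. Separated pairs do exist:
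take $f=g=X^2-1$, $x=1+\sqrt2$ and $y=1-\sqrt2$. For non-monic polynomials,
Corollary~\ref{diagonal}(c) leaves only the case of two small orbits belonging
to separated pairs. By Proposition~\ref{transfer}, the polynomial case would
be complete if one knew that every high sequence whose degrees tend to
infinity is branched. This is much weaker than the bound in
Proposition~\ref{large}, but we know no unconditional proof. Subvarieties of
higher dimension in products of grand orbits of different maps, as in
\cite[Conj.~1]{Sch}, are also beyond the arguments given here.

\end{document}
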